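# The growth of unitary vertex operator algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be any simple unitary vertex operator algebra. We prove that $\log\dim V_n\sim 2\pi\sqrt{c_{\rm eff}\,n/6}$ for a rational number $c_{\rm eff}$. More precisely, $V$ embeds, with a background charge, in the tensor product of a Heisenberg algebra and a strongly rational unitary vertex operator algebra, and this tensor product has the same growth as $V$. Neither rationality nor finite generation of $V$ is assumed. As an application we determine all non-rational $V$ with $c_{\rm eff}<3/2$.

## 1 Introduction

This paper concerns the size and structure of an arbitrary simple unitary vertex operator algebra $V$. One standard source of non-rational examples is the fixed-point algebras $U^G$ of compact groups, studied by Dong, Li and Mason [DLM1]. If $U$ is strongly rational and $G$ is finite, then $U^G$ is again strongly rational [Ri], but this fails for infinite $G$. The simplest case is $L(1,0)=V_{A_1}^{SO(3)}$, which lies in the fixed-point algebra $M(1)$ of a maximal torus. Another source is the Virasoro algebras $L(c,0)$ with $c>1$, and the $W$-algebras (cf. [KMP]). The algebra $L(c,0)$ also lies in $M(1)$, once the conformal vector is shifted by a background charge [BS]. For every $c\ge1$ its weight spaces grow at the same exponential rate as those of $M(1)$. We shall see that every unitary vertex operator algebra follows this pattern.

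Write $\omega$, $c$ and $\theta$ for the conformal vector, central charge and antilinear involution of $V$, and put $\partial=L_{-1}$. Vectors fixed by $\theta$ are called *Hermitian*. By a *realization* of $V$ we mean an injective homomorphism of graded vertex algebras, commuting with $\theta$, of the form
$$\iota:V\longrightarrow M_{\mathfrak h}(1)\otimes R,\qquad \iota(\omega)=\nu+\partial y. \tag{$*$}$$
Here $M_{\mathfrak h}(1)$ is the Heisenberg algebra of rank $r=\dim\mathfrak h\geq 0$, and $R$ is a strongly rational unitary vertex operator algebra of central charge $c_R$. The vector $\nu$ is the usual conformal vector of the tensor product, and $y\in\mathfrak h$ is Hermitian. It follows that
$$c=r+c_R+12(y,y).$$

The main result, Theorem 5.6, says that every $V$ has a realization for which
$$\log\dim V_n\sim 2\pi\sqrt{(r+c_R)\,n/6}\qquad(n\to\infty).$$
So the effective central charge
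$$c_{\rm eff}=\lim_{n\to\infty}\frac{3\,(\log\dim V_n)^2}{2\pi^2 n}$$
always exists and is always a *rational number*, although $c$ can be any real number $\ge1$. (We exclude $V=\mathbb C\mathbf 1$ from statements about $\dim V_n$.)

For strongly rational $V$ this is Cardy's formula [C] together with the rationality theorem of [AM], [DLM2]. Both rest on modular invariance, which is not available here. The closest earlier result is that of Dong, Ren, Xu and Zhu [DRXZ], who prove that a simple unitary vertex operator algebra is rational if and only if it is $C_2$-cofinite. We use their theorem, and our result describes the algebras that it leaves out. We also show that a non-rational $V$ with $c_{\rm eff}<3/2$ is one of $L(c,0)$, $M(1)^+$ and $M(1)$. For earlier classification results at $c=1$ see [CGG], [GR].

The proof is analytic. We put $V$ on a circle and let the radius tend to infinity. Vectors of large weight orthogonal to $C_2(V)$ then converge to a ground state on the line, and the Gibbs states converge to a thermal state. In either state, modular theory splits the fields of $V$ into homogeneous components, which lie in a larger unitary vertex operator algebra $W$. In the ground state $W$ has a Heisenberg tensor factor, and this allows an induction on $c$. In the thermal state the central charge of $W$ is bounded by the growth of $V$.

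Several ingredients have a history. Dual nets come from [BS], [GLW]. Their analogues for ground states and thermal states appear in [Ta] and [CLTW]. Local energy bounds were used to prove strong locality in [CTW], and strong locality in the vacuum representation is now known in general [WY]. Limits built from the high-weight part of $V/C_2(V)$ occur in [DRXZ]. The idea that points of the associated variety should give free field realizations was proposed, for a different class of algebras, in [BMR].

Section 2 contains the energy bounds and Section 3 the construction of the two states. The fields are decomposed in Section 4, the main theorem is proved in Section 5, and the applications are in Section 6.

## 2 Energy bounds

Let $P$ be a positive self-adjoint operator on a Hilbert space $\mathcal H$. Write $E_\lambda$ for its spectral projection for $[0,\lambda]$, and $\mathcal H^\infty$ for its space of smooth vectors. A sesquilinear form $A$ on $\bigcup_\lambda E_\lambda\mathcal H$ is *$P$-bounded* if $\|E_\lambda AE_\lambda\|\le C(1+\lambda)^d$ for some $C$ and $d$. Put $A(x)=e^{ixP}Ae^{-ixP}$ and $A(f)=\int f(x)A(x)\,dx$.

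Then $A(f)$ preserves $\mathcal H^\infty$, and $\|A(f)(1+P)^{-N}\|$ is at most $C$ times a seminorm of $f$, where $N$ and the seminorm depend only on $d$. Conversely, a translation covariant operator-valued distribution with such a bound comes from a $P$-bounded form [FrH].

For $\rho\ge1$ we use the coordinate $x$ given by $z=e^{ix/\rho}$, as in [Z]. On the Hilbert completion of $V$ put $P=L_0/\rho$, and let $a(x)$ be the field of $a\in V$ in this coordinate. Thus $a(x)=(iz/\rho)^dY(a,z)$ if $a$ is primary of weight $d$. We have
$$a(x)^*=(\theta a)(x),\qquad a(x)=e^{ixP}a(0)e^{-ixP},\qquad a(x)b(x')=\big(Y(a,x-x')b\big)(x'). \tag{2.1}$$
Products $a_1(x_1)\cdots a_k(x_k)$ converge for $\operatorname{Im}x_1<\dots<\operatorname{Im}x_k$, and at real points they are understood as boundary values. Put $T=-\omega/2\pi$, so that $T(x)=(2\pi\rho^2)^{-1}\big(\sum_m L_me^{-imx/\rho}-c/24\big)$. Smearing over one period, we have
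$$i[T(f),a(x)]=\sum_{n\ge0}\frac{f^{(n)}(x)}{n!}\,(L_{n-1}a)(x). \tag{2.2}$$

The Virasoro action integrates to the diffeomorphism group [GW]. Let $g>0$ be smooth and periodic. The map $x\mapsto\int dx/g$ takes our circle to one of radius $\rho'\ge\rho/\max g$. It is implemented by a unitary $U$ with
$$U\big(T(g)+K(g)\big)U^*=\frac{L_0-c/24}{\rho'},\qquad K(g)=\frac c{12\pi}\int\big((\sqrt g)'\big)^2dx. \tag{2.3}$$
By approximation, this gives the energy inequality of [FeH]:
$$T(g)\ge -K(g)-\tfrac{c}{24}\max g\qquad(g\ge0). \tag{2.4}$$

**Proposition 2.1** *For $a\in V_d$ there is a constant $C$ such that $\|E_\lambda a(0)E_\lambda\|\le C\lambda^d$ for all $\lambda,\rho\ge1$.*

**Proof:** Replacing $\rho$ by $\lambda\rho$ reduces us to $\lambda=1$. Fix an integer $D\geq d$. Constants $C$ may depend on $V$ and $D$, but not on $\rho$. For $0<\sigma\le1$ put
$$\gamma(\sigma)=\max\big\{\|(\sigma^{L_0}a)(i\sigma)E_1\|:\ a\in V_{\le D},\ \|a\|\le1\big\},\qquad\gamma=\sup_\sigma\gamma(\sigma).$$
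For each $\rho$ the number $\gamma$ is finite by (2.1), since $E_1$ has finite rank. Also $\|E_1a(0)E_1\|\le e\gamma\|a\|$ on $V_{\le D}$. So it suffices to bound $\gamma$ independently of $\rho$.

Let $a$ be a homogeneous unit vector of weight $n\le D$, and let $\psi=E_1\psi$ be a unit vector. The function $h(z)=z^{2n}\langle\psi,(\theta a)(-z)a(z)\psi\rangle$ is holomorphic for $|z|\le1$. The Cauchy–Schwarz inequality and locality give $|h(z)|\le\gamma^2|\operatorname{Im}z|^{-2n}$ there. The maximum principle, applied to $(1-z^2)^{2n}h(z)$, now gives $|h|\le C\gamma^2$ for $|z|\le1/2$.

The coefficient of $z^j$ in $h$ is $\langle\psi,w_j(0)\psi\rangle$, where $w_j\in V_j$ depends only on $a$. For $j\le D$ it is therefore at most $C\gamma$ in modulus. Hence
$$\gamma(\sigma)^2\le C\big(\gamma+\gamma^2\sigma^{D+1}\big)\qquad(\sigma\le1/4). \tag{2.5}$$

Next we claim that there is $N_0$, *depending only on $c$*, such that
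$$\gamma(\sigma)\le C\delta^{-N_0}\gamma(\delta\sigma)\qquad(0<\delta,\sigma\le1). \tag{2.6}$$
Put $q=e^{iz/\rho}$ and $s=1-1/\rho$, and consider the vector field $v(z)=i(1-q)/(1-sq)$. It is bounded on $\operatorname{Im}z\ge-1/2$, uniformly in $\rho$. We have $v(0)=0$, $v'(0)=1$, and $v(i\sigma)/i\ge\sigma/4$ for $0\le\sigma\le1$. On the real line, $|v|\le2$ and $\operatorname{Im}v=\frac{1+s}2|v|^2$, and the integral of $|v'|^2$ over a period is at most $2\pi$.

The operator $\Lambda=iT(v)$ involves only the $L_m$ with $m\ge0$, so it preserves the range of $E_1$. Apply (2.4) to the functions $\operatorname{Im}v$, $3\pm\operatorname{Im}v$ and $3\pm\operatorname{Re}v$. We obtain $\operatorname{Re}\Lambda\le N_1$ and $\|\Lambda E_1\|\le N_1$, with $N_1$ depending only on $c$.

Now solve the equations
$$i\dot\sigma=v(i\sigma),\qquad \dot a=\sum_{n\ge1}\frac{v^{(n)}(i\sigma)}{n!}L_{n-1}a,\qquad\dot\psi=\Lambda\psi,$$
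with $a\in V_{\le D}$ and $\psi=E_1\psi$. By (2.2), the vector $\Psi=a(i\sigma)\psi$ satisfies $\dot\Psi=\Lambda\Psi$. The passage from $\delta\sigma$ to $\sigma$ takes time $\tau\le\log(1/\delta)+C$. During this time $\|\Psi\|$ grows, and $\|\psi\|$ shrinks, by a factor of at most $e^{N_1\tau}$.

Write $a=\sigma^{L_0}b$. Then $\|\dot b\|\le C\sigma\|b\|$ and $\int\sigma\,d\tau\le4$, so $\|b\|$ changes by a bounded factor. Since the final values of $b$ and $\psi$ can be prescribed, (2.6) holds with $N_0=2N_1$.

Combining (2.5) and (2.6) gives $\gamma^2\le C\delta^{-2N_0}(\gamma+\gamma^2\delta^{D+1})$. Choose $D>2N_0$, and then $\delta$ small. $\square$

**Proposition 2.2** *For each $a\in V$ there is an $N$ with the following property. If $I$ is a bounded open interval and $f\in C_c^\infty(I)$, then there are a real $g\in C_c^\infty(I)$ and a constant $C$ such that*
$$\|a(f)\psi\|+\|a(f)^*\psi\|\le C\,\|(T(g)+i)^N\psi\| \tag{2.7}$$
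*for all large $\rho$ and all smooth $\psi$.*

**Proof:** Let $0\le g\le1$ have a smooth square root and be equal to $1$ on an open interval containing $\operatorname{supp}f$. Apply (2.3) to $g_\eta=(g+\eta)/(1+\eta)$, where $\eta>0$. Then $\rho'\ge1$ and $K(g_\eta)\le K(g)$.

By Proposition 2.1 we may integrate (2.2) on smooth vectors (cf. [CKLW, §6]). So $U$ transforms the fields by the usual change of coordinates, which near $\operatorname{supp}f$ is a translation. Proposition 2.1, on the circle of radius $\rho'$, now gives (2.7) with $g_\eta$ in place of $g$ and with $C$ independent of $\eta$ and $\rho$. Let $\eta\to0$. $\square$

## 3 Ground states and thermal states

We treat two cases in parallel.

| | algebra $\mathcal B$ | $\epsilon(x)$ | set $O$ | symmetry $\alpha_u$ |
|---|---|---|---|---|
| Case I | $V/C_2(V)$ | $1$ | $\mathbb R$ | $x\mapsto x+u$ |
| Case II | Zhu's algebra $A(V)$ | $x$ | $\mathbb R\setminus\{0\}$ | $x\mapsto e^ux$ |

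A functional $\chi\in\mathcal B^*$ determines symmetric, $\alpha$-covariant rational functions $\langle a_1(x_1)\cdots a_k(x_k)\rangle_\chi$. They obey the operator product expansion, and $\langle a(1)\rangle_\chi=\chi(a)$. In Case I they are the functions $\chi(Y(a_1,x_1)\cdots Y(a_k,x_k)\mathbf 1)$. In Case II they are matrix coefficients of an admissible module with top level $A(V)$ [Z].

For $a\in V_d$ and $X=a_1(x_1)\cdots a_k(x_k)$, the function $\epsilon(x)^d\langle a(x)X\rangle_\chi$ has poles only at the $x_j$, and it is bounded at infinity. Explicitly,
$$\epsilon(x)^d\langle a(x)X\rangle_\chi=\langle X\rangle_{a\chi}+\sum_{j}\sum_{m\ge0}\frac1{m!}\,\partial_{x_j}^m\!\Big(\frac{\epsilon(x_j)^d}{x-x_j}\Big)\big\langle\cdots(a_{(m)}a_j)(x_j)\cdots\big\rangle_\chi, \tag{3.1}$$
where $(a\chi)(b)=\chi(ab)$. Conversely, the residue theorem shows that every family of functions with these properties comes from some $\chi\in\mathcal B^*$.

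Suppose that the form $\langle(\theta a)(-i)\,b(i)\rangle_\chi$ on $V$ is positive semidefinite. Let $\mathcal H$ be the associated Hilbert space, and write $b(i)\Omega$ for the class of $b$. For large $N$, the Taylor series of
$$\prod_{j<l}(z_j-z_l)^N\,a_1(z_1)\cdots a_k(z_k)\Omega$$
at $(i,\dots,i)$ extends holomorphically to the product of upper half-planes, because its Gram kernel does. Its boundary values define vectors $X\Omega$ for $X$ in the algebra $\mathcal P$ of words in the $a(f)$, $f\in C_c^\infty(O)$.

The algebra $\mathcal P$ acts on $\mathcal P\Omega$. The fields are local, they satisfy (2.2), and $a(f)^*\supset(\theta a)(\bar f)$. By uniqueness of analytic continuation (the Reeh–Schlieder argument), the vectors $a(f)\Omega$ with $f$ supported in any fixed interval of $O$ span a dense subspace. The symmetry $\alpha_u$ is implemented by a unitary group $e^{iuH}$. In Case I we have $H\ge0$, since $\|a(i\sigma)\Omega\|$ stays bounded as $\sigma\to\infty$.

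We call $\chi$ *admissible* if this positivity holds and if bounds of the form (2.7) hold on $\mathcal P\Omega$ for all intervals $I$ with compact closure in $O$.

**Lemma 3.1** *Let $\chi$ be admissible, with $\chi(\mathbf 1)=1$ and $|\chi(\omega^k)|\le C^k$ for all $k$. Then $\chi$ is the barycenter of a probability measure on a compact set of admissible characters of $\mathcal B$. For an admissible character, $\ker H=\mathbb C\Omega$.*

**Proof:** For $q\in V_d$ choose a real $f\in C_c^\infty(0,\infty)$ with $\int f\epsilon^{-d}=1$. Put $q_L=L^{-1}\int_L^{2L}\alpha_u(q(f))\,du$, and extend linearly in $q$. By (3.1), $\langle q_LX\rangle_\chi\to\langle X\rangle_{q\chi}$ as $L\to\infty$.

By the mean ergodic theorem, $q_L\Omega$ converges in norm, while $X^*q'_{L'}\Omega$ is bounded in $L'$. Hence the two iterated limits of $\langle q_Lq'_{L'}X\rangle_\chi$ agree. This says that $\chi(qq'b)=\chi(q'qb)$ for all $q,q',b$. So $\chi$ factors through the largest commutative quotient of $\mathcal B$, which is a $*$-algebra with $q^*=\theta q$.

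We also have $\langle q_L^*Xq_L\rangle_\chi\to\langle X\rangle_{q^*q\chi}$. Therefore $\psi=q^*q\chi$ is admissible, with the same constants in (2.7). In particular $\chi$ is a positive functional. The hypothesis says that $\omega$ is bounded in its GNS representation. For homogeneous $a$ and $f$ as above,
$$\psi(a^*a)\le\langle a(f)^*a(f)\rangle_\psi\le C\,\big\langle(T(g)^2+1)^N\big\rangle_\psi .$$
By (3.1), the right side is the value of $\psi$ on a fixed polynomial in $\omega$. So every $a$ is bounded in the GNS representation.

Thus $\chi$ is a probability measure of full support on the spectrum of a commutative $C^*$-algebra. By the Stone–Weierstrass theorem, each point of the spectrum is a pointwise limit of functionals $q^*q\chi$. It is therefore admissible, since each correlation function depends on only finitely many values of the functional.

Finally, for a character, the projection of $a(f)\Omega$ onto $\ker H$ has squared norm $\chi(a^*a)=|\chi(a)|^2$. So it is a multiple of $\Omega$. $\square$

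**Proposition 3.2** *If $V$ is not $C_2$-cofinite, then $V/C_2(V)$ has an admissible character $\chi$ with $\chi(\omega)<0$.*

**Proof:** For infinitely many $n$ there is a unit vector $b_n\in V_n$ orthogonal to $C_2(V)$. By taking adjoints we see that if $a\in V_{\le d}$, then each mode of $a$ which lowers weights by more than $d$ kills $b_n$. Put $\rho=\sqrt n$.

We first estimate the Virasoro correlators. Let $\mathcal Y$ be the space of vectors in $V_{\le n}$ killed by all $L_m$ with $m\ge3$. It is stable under $L_0$, $L_1$ and $L_2$, which have norm $O(\rho^2)$ on it. Let $b,b'\in\mathcal Y$. In $\langle b,\omega(z_1)\cdots\omega(z_k)b'\rangle$, move the modes $L_m$ of $\omega(z_1)$ with $m\ge0$ to the right, and the others to the left. This produces:

- at most six terms with $k-1$ fields, in which $b$ or $b'$ is replaced by its image under an operator on $\mathcal Y$ of bounded norm;
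- commutator terms with fewer fields, whose coefficients tend as $n\to\infty$ to multiples of negative powers of $z_1-z_j$.

By induction, these correlators are locally bounded off the diagonals, uniformly in $n$. Their poles have bounded order, so the moments of each $T(g)$ in the states $b_n$ are bounded. Moreover, if we let $n\to\infty$ and then move real points $z_j$ far apart, the commutator terms disappear, and what remains is at most $C^k$.

By Proposition 2.2, $\langle b_n,a(0)b_n\rangle$ is bounded for each $a$. Pass to a subsequence along which it converges for all $a$, and call the limit $\chi(a)$. For $N$ large and even, the function
$$\prod_{j<l}\Big(2\rho\sin\frac{z_j-z_l}{2\rho}\Big)^N\langle b_n,a_1(z_1)\cdots a_k(z_k)b_n\rangle$$
is a trigonometric polynomial in the $z_j/\rho$, of degree bounded independently of $n$. By (2.1), its Taylor coefficients at the origin converge. Hence it converges locally uniformly to a polynomial.

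So the smeared correlators converge to the boundary values of the rational functions $\chi(Y(a_1,z_1)\cdots Y(a_k,z_k)\mathbf 1)$. Positivity and (2.7) pass to the limit. By positivity and translation invariance, the Laurent polynomial $\chi(Y(a,x)b)$ is bounded at infinity. Hence $\chi$ vanishes on $C_2(V)$.

Thus $\chi$ is admissible, $|\chi(\omega^k)|\le C^k$, and $\chi(\omega)=-1$. Apply Lemma 3.1. $\square$

Put $Z(\beta)=\sum_n(\dim V_n)e^{-\beta n}$. If this is finite for all $\beta>0$, define
$$c_-=\liminf_{\beta\to0}\Big(-\frac{6\beta^2}{\pi^2}\,\frac{Z'(\beta)}{Z(\beta)}\Big).$$

**Proposition 3.3** *Suppose that $c\ge1$ and $\log Z(\beta)=O(1/\beta)$. Then $A(V)$ has an admissible character $\chi$ with*
$$c-c_-\le24\,\chi(\omega)\le c-1.$$

**Proof:** Let $\beta\to0$ along a sequence which attains the lower limit, and put $\rho=2\pi/\beta$. Consider the Gibbs states $\langle X\rangle_\rho=Z(\beta)^{-1}\operatorname{Tr}Xe^{-2\pi P}$. The constant mode of $\omega(x)$ is $\omega_0=-(L_0-c/24)/\rho^2$.

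The probability that $L_0>t\rho^2$ is at most $e^{-\pi t\rho}Z(\beta/2)$. So, along a subsequence, the law of $\omega_0$ converges with all its moments to a compactly supported measure $\mu$. The mean of $\mu$ is $-c_-/24$.

An irreducible unitary Virasoro module with $c\ge1$ has character $q^h/\prod_k(1-q^k)$ or $q^h(1-q^m)/\prod_k(1-q^k)$. In the Gibbs state of such a module, $L_0-h$ has mean $\rho^2/24+O(\rho)$ and variance $O(\rho^3)$, uniformly in the module. Hence $\mu$ is supported in $(-\infty,-1/24]$.

The correlators $\langle a_1(z_1)\cdots a_k(z_k)\rangle_\rho$ are elliptic functions with periods $2\pi\rho$ and $2\pi i$. Zhu's recursion [Z] reads
$$\langle\omega(z)X\rangle_\rho=\langle\omega_0X\rangle_\rho+\sum_j\sum_{m\ge0}\frac{(-1)^m}{m!}\,\zeta_\rho^{(m)}(z-z_j)\big\langle\cdots(\omega_{(m)}a_j)(z_j)\cdots\big\rangle_\rho ,$$
where the kernel $\zeta_\rho(z)$ tends to $\frac12\coth\frac z2$. Inserting $\omega_0$ in the unnormalized trace amounts to applying $\rho^{-1}$ times the derivative in the imaginary period. The terms in which this operator falls on $\zeta_\rho$ tend to zero. So the Virasoro correlators converge. Their limit is the $\mu$-average of the solutions of the limiting recursion in which $\omega_0$ is a scalar.

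By Proposition 2.2 all one-point functions are bounded, and we may assume that they converge. An elliptic function of $z$ is determined by its principal parts and one constant Laurent coefficient. For $\langle a(z)X\rangle_\rho$ these data are correlators with fewer fields. By induction, all correlators converge to rational functions of the $e^{z_j}$ which are bounded as $\operatorname{Re}z_j\to\pm\infty$. In the coordinate $x=e^z$ they are therefore the functions of Case II, for some $\chi\in A(V)^*$.

For $0<\operatorname{Im}z_1<\dots<\operatorname{Im}z_k<\pi$, the operators $Z(\beta)^{-1/2}a_1(z_1)\cdots a_k(z_k)e^{-\pi P}$ are Hilbert–Schmidt. Their inner products are the correlators with the conjugate fields at the conjugate points. On the line $\operatorname{Im}z=0$ the fields act by left multiplication, and on $\operatorname{Im}z=\pi$ by right multiplication. These lines become the two halves of $O$. Hence positivity and (2.7) pass to the limit, and $\chi$ is admissible.

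The change of coordinate adds $c/24$ to $\omega_0$. So the law of $\omega\in A(V)$ under $\chi$ is $\mu$ translated by $c/24$. Apply Lemma 3.1, and choose a character whose value on $\omega$ is at least the mean. $\square$

## 4 Decomposition of the fields

Assume that $c\ge1$, and fix an admissible character $\chi$. We suppose that $\chi(\omega)<0$ in Case I and that $24\chi(\omega)\le c-1$ in Case II. Until Proposition 5.5 we work in the Hilbert space $\mathcal H$ of $\chi$.

**Lemma 4.1** *The action of $\mathcal P$ and the bounds (2.7) extend to a domain $\mathcal D\supset\mathcal P\Omega$ with the following properties. For real $f\in C_c^\infty(O)$, the operator $T(f)$ is essentially self-adjoint on $\mathcal D$. The group $e^{isT(f)}$ preserves $\mathcal D$ and transforms the fields according to the flow of $f$.*

**Proof:** Let $\mathcal F$ be the Hilbert completion of $M(1)$, and let $\mathcal F^\infty$ be the space of smooth vectors for its $L_0$. Transfer the Hermitian current $h$ to the line by the Cayley transform, so that $h(x)h(x')\sim-(x-x')^{-2}$. Put $\kappa=\sqrt{(c-1)/12}$ and $p(x)=p_0/\epsilon(x)$. The field
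$$\omega^F=-\tfrac12:\!(h+p)^2\!:+\,\kappa\,\partial(h+p)$$
is a Virasoro field of central charge $c$ [BS]. Our assumption on $\chi(\omega)$ allows us to choose $p_0$ real so that the vacuum expectation of $\omega^F$ is $\chi(\omega)/\epsilon^2$. Its correlators satisfy (3.1), so they agree with those of $\omega$.

Let $\mathcal F_0$ be the closure in $\mathcal F^\infty$ of the span of the words in the $T^F(f)$, $f\in C_c^\infty(O)$, applied to the vacuum. We may regard $\mathcal F_0$ as a subspace of $\mathcal H$. By the Reeh–Schlieder argument, $\mathcal F_0$ is also the closure of the space $\mathcal E$ of finite energy vectors $a^F(i)\Omega$, where $a$ runs over the Virasoro subalgebra.

Let $f$ be a real smooth vector field on the circle which vanishes to fourth order at $x=0$ and $x=\infty$. Then $T^F(f)$ is a sum of smeared Virasoro and Heisenberg fields and a constant. So $e^{iT^F(f)}$ acts on $\mathcal F^\infty$, continuously in $f$ [TL].

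If $f$ is a trigonometric polynomial, then $T^F(f)$ preserves $\mathcal E$ by the residue theorem. Also $\mathcal E$ consists of analytic vectors for $T^F(f)$ in each Sobolev norm. Hence $e^{isT^F(f)}$ preserves $\mathcal F_0$. By approximation, the same holds for $f\in C_c^\infty(O)$.

Use (2.7) repeatedly, commuting the $T(g)$ to the right by (2.2). This shows that each $X\in\mathcal P$ extends to a continuous map $\mathcal F_0\to\mathcal H$. Put $\mathcal D=\mathcal P\mathcal F_0$.

Let $X_s$ be the transform of $X$ by the flow of $f$. For $\xi\in\mathcal F_0$, the curve $\psi_s=X_se^{isT^F(f)}\xi$ satisfies $\dot\psi_s=iT(f)\psi_s$. Inner products of such curves are therefore constant. So they define a unitary group which preserves $\mathcal D$, and whose generator is the closure of $T(f)$. $\square$

For an open set $J\subset O$, let $\mathcal A(J)$ be the von Neumann algebra generated by the closures of the $a(f)$ with $f\in C_c^\infty(J)$.

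**Lemma 4.2** *If $J$ and $J'$ are disjoint, then $\mathcal A(J)$ and $\mathcal A(J')$ commute. The vector $\Omega$ is cyclic for $\mathcal A(J)$ whenever $J$ is nonempty.*

**Proof:** With $a,f,g,N$ as in (2.7), put $A=a(f)$, $Q=(T(g)+i)^N$ and $S=AQ^{-1}$. The domain $\mathcal D$ is a core for $Q$. So $S$ is bounded, and $A$ is affiliated with the algebra generated by $S$ and the $e^{isT(g)}$.

Define $A',Q',S'$ in the same way for $J'$. By Lemma 4.1, $e^{isT(g')}$ commutes with $A$ and $Q$, and symmetrically. For $\psi,\psi'\in\mathcal D$ we get
$$\langle SQ\psi,S'Q'\psi'\rangle=\langle A\psi,A'\psi'\rangle=\langle A'^*\psi,A^*\psi'\rangle=\langle S'^*Q\psi,S^*Q'\psi'\rangle .$$
So $S'$ commutes with $S^*$. In the same way it commutes with $(A^*Q^{*-1})^*\supset Q^{-1}A$. Hence it commutes with $Q^{-1}S$, and so with $S$. Cyclicity follows from the density of the vectors $a(f)\Omega$. $\square$

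Let $M=\mathcal A(0,\infty)$, and let $\Delta$ be its modular operator with respect to $\Omega$.

**Lemma 4.3** *There is a unitary representation of the affine group on $\mathcal H$, with translations $U(x)=e^{ixP}$ and dilations $D(\lambda)$, such that*
$$P\ge0,\qquad\ker P=\mathbb C\Omega,\qquad\Delta^{it}=D(e^{-2\pi t}),\qquad U(x)MU(-x)=\mathcal A(x,\infty)\quad(x\ge0).$$
*We have $e^{iuH}=U(u)$ in Case I and $e^{iuH}=D(e^u)$ in Case II.*

**Proof:** In Case I take $P=H$. Borchers' theorem [Bo] gives $\Delta^{it}U(x)\Delta^{-it}=U(e^{-2\pi t}x)$.

In Case II, let $\mathsf H_+$ and $\mathsf H_-$ be the closed real spans of the vectors $a(f)\Omega$, with $a$ Hermitian and $f$ real and supported in the positive and the negative half-line respectively. They are standard subspaces, invariant under dilations.

The two-point functions are rational, so the dilations satisfy the KMS condition on $\mathsf H_+$. They are therefore its modular group. It follows that the invariant cyclic subspace $\mathsf H_-\subset\mathsf H_+'$ is all of $\mathsf H_+'$ (see [L] for these two facts). Since $\mathsf H_+\subset\overline{M_{sa}\Omega}$ and $\mathsf H_-\subset\overline{M'_{sa}\Omega}$, both inclusions are equalities. Thus $\Delta^{it}=D(e^{-2\pi t})$.

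Now $\mathcal A(1,\infty)\subset M$ is a half-sided modular inclusion. Wiesbrock's theorem [W], [AZ] supplies $U(x)$ with $P\ge0$. The algebra $\bigcap_x\mathcal A(x,\infty)$ is central in $M$, so it is fixed by the modular group. It is therefore trivial by Lemma 3.1. The mean ergodic theorem then gives $\ker P=\mathbb C\Omega$. $\square$

Put $M_x=U(x)MU(-x)$ and $\mathcal N(x,x')=M_x\cap M_{x'}'$. The algebras $\mathcal N(I)$ are covariant under the affine group, and they commute for disjoint intervals. Also $\mathcal A(I)\subset\mathcal N(I)$ for $I\subset(0,\infty)$.

By the Stone–von Neumann theorem we may write $\Omega^\perp=L^2(\mathbb R_+,dk/k;\mathcal K)$, with $P=k$ and $(D(\lambda)F)(k)=F(\lambda k)$. The modular conjugation commutes with $P$ and with $D(\lambda)$. So it acts pointwise, by a conjugation $\xi\mapsto\bar\xi$ of $\mathcal K$.

**Lemma 4.4** *For $a\in V_d$ there are $\xi_1,\dots,\xi_d\in\mathcal K$ such that, for $f\in C_c^\infty(0,\infty)$, the component of $a(f)\Omega$ in $\Omega^\perp$ is*
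$$F_f(k)=\sum_{m=1}^dk^m\xi_m\int f(x)\,\epsilon(x)^{m-d}e^{ikx}\,dx. \tag{4.1}$$

**Proof:** We may take $a$ Hermitian and $f$ real, with support in $(x_0-\delta,x_0+\delta)$. Then $e^{-ik(x_0-\delta)}F_f$ is fixed by the Tomita operator of $M$. So it extends holomorphically to the upper half-plane, with $L^2$ norm at most $\|F_f\|$ on each ray. The boundary values satisfy $F_f(-k)=\overline{F_f(k)}$. Using $M'$, we find that $e^{-ik(x_0+\delta)}F_f$ extends to the lower half-plane, with the same bound and the same rule.

Hence $F_f$ is entire and vanishes at $0$. Cauchy's estimate on $|k|\le1/\delta$ shows that the coefficient of $k^m$ in $e^{-ikx_0}F_f$ has norm at most $C_m\delta^m\|F_f\|$.

Write $F_f=\sum k^nc_n(f)$. Define $\mathcal K$-valued distributions $\xi_m(f)$ by the identity of formal series
$$\sum_m k^m\xi_m(f)=\sum_n k^nc_n(fe^{-ikx}).$$
Then $F_f=\sum k^m\xi_m(fe^{ikx})$. Covariance under $\alpha$ gives $\xi_m(f)=\xi_m\int f\epsilon^{m-d}$, with $\xi_m\in\mathcal K$.

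Finally take $f_\delta(x)=\delta^{-1}f_1((x-x_0)/\delta)$ with $\int f_1=1$. The two-point function of $a$ has a pole of order at most $2d$, so $\|F_{f_\delta}\|=O(\delta^{-d})$. Apply the Cauchy estimate to the functions $(x-x_0)^lf_\delta$. It gives $\xi_m(f_\delta)=O(\delta^{m-d})$. Therefore $\xi_m=0$ for $m>d$. $\square$

Let $\mathcal D'$ consist of the vectors $w\Omega$, where $w\in M'$ is norm-smooth under conjugation by the affine group. It is dense, and it is invariant under $D(\lambda)$ and under $U(x)$ for $x\le0$. So it is a core for every power of $P$. For $f\in C_c^\infty(0,\infty)$ we have $a(f)w\Omega=wa(f)\Omega$.

**Lemma 4.5** *For real $u\in C_c^\infty(0,\infty)$ we have $\pm T(u)\le C_u(1+P)$ as forms on $\mathcal D'$.*

**Proof:** We use the coordinate $s=\int dx/\epsilon$, in which $H$ generates translations. This rescales the test functions and changes $T$ by a scalar.

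Let $g>0$ be such that $g-1$ has compact support in the region $x>0$ and $\int(1/g-1)\,ds=0$. Then $\int ds/g$ is a compactly supported diffeomorphism. The group of such diffeomorphisms of an interval is simple, so this one is a product of flows. Hence it is implemented by a unitary $U\in M$, and (2.2) integrates, as in (2.3), to
$$U^*HU=H+T(g-1)+K(g)\quad\text{on }\mathcal D'.$$

In Case I the left side is positive, so $T(g-1)+K(g)\ge-P$.

In Case II, let $g-1$ be supported in $x<b$. Then $U$ commutes with $M_b$. Let $\Delta_b$ be the modular operator of $M_b$. For $w\in M_b$,
$$\|\Delta^{1/2}Uw\Omega\|=\|w^*U^*\Omega\|=\|w^*\Omega\|=\|\Delta_b^{1/2}w\Omega\|.$$
Thus $U^*\Delta U\le\Delta_b$. Since the logarithm is operator monotone, $U^*HU\ge H-bP$.

So in both cases $T(g-1)+K(g)\ge-bP$, where $b=1$ in Case I.

We may assume that $|u|\le1/2$. Choose a test function $v$ with $\int v=\int((1+u)^{-1}-1)$, supported in $(1,2)$ in Case I and in $(-2,-1)$ in Case II. For large $L$, define $g$ by
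$$1/g(s)=(1+u(s))^{-1}-L^{-1}v(s/L).$$
Then $b$ can be chosen independent of $L$, and $K(g)\to K(1+u)$. The two-point function shows that $T(g-1-u)\Omega$ converges to a multiple of $\Omega$. So $T(g-1-u)$ converges to a scalar on $\mathcal D'$. This bounds $T(u)$ from below. Now replace $u$ by $-u$. $\square$

By a *field* we now mean a $P$-bounded form $A$ such that $A(f)$ commutes weakly on $\mathcal H^\infty$ with $\mathcal N(I)'$ whenever $\operatorname{supp}f\subset I$. Averaging elements of $\mathcal N(I)'$ over small translations shows that this is the same as asking that the closure of $A(f)$ be affiliated with $\mathcal N(I)$ (cf. [DSW]).

So any two fields commute when smeared in disjoint intervals, and a field $A$ is determined by the vector $A(i)\Omega$. Let $W_n$ be the space of fields with $D(\lambda)AD(\lambda)^{-1}=\lambda^nA$, and put $W=\bigoplus_{n\in\mathbb Z}W_n$. For $A\in W_n$, the component of $A(i)\Omega$ in $\Omega^\perp$ has the form $k^ne^{-k}\xi$. Hence $W_0=\mathbb C1$ and $W_n=0$ for $n<0$.

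**Proposition 4.6** *For $a\in V_d$ there are $a^{[m]}\in W_m$ such that*
$$a(x)=\sum_{m=0}^d\epsilon(x)^{m-d}\,a^{[m]}(x)\qquad(x>0). \tag{4.2}$$

**Proof:** Fix an interval $I$ with compact closure in $(0,\infty)$. In Case I consider the distributions $\lambda^{-d}D(\lambda)a(x/\lambda)D(\lambda)^{-1}$. In Case II consider $U(x_0)a(x-x_0)U(-x_0)$ for small $x_0\ge0$. When smeared in $I$, they are affiliated with $\mathcal N(I)$. Their action on $\Omega$ is that of $a(x)$, with $\epsilon$ replaced by $1/\lambda$ and by $x-x_0$ respectively.

Take $d+1$ values of the parameter and invert a Vandermonde matrix. We obtain linear combinations $a^{[m]}(x)$ of these distributions, with smooth coefficients, such that $a^{[0]}=\chi(a)$ and $a^{[m]}(x)\Omega=k^me^{ikx}\xi_m$ for $m\ge1$. As operators on $\mathcal D'$ they are determined by these vectors. So they do not depend on the choices, they satisfy (4.2), and they are covariant under dilations and under those translations to the left which keep the support in $(0,\infty)$.

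For $a=\omega$, Lemma 4.5 shows that each $\omega^{[m]}(f)$ is bounded as a form by $1+P$. By covariance, so are its iterated commutators with $P$. Hence $\omega^{[m]}(f)$, and with it $T(f)$, maps the domain of $P^{l+1}$ boundedly to that of $P^l$ for all $l$ [RS, §X.5].

Now (2.7) shows that $a(f)(1+P)^{-N}$ is bounded for every $a\in V$. The same is then true of $a^{[m]}(f)(1+P)^{-N}$, which depends continuously on $f$ by the closed graph theorem. So $a^{[m]}$ is given by a $P$-bounded form, and this form is a field of degree $m$. $\square$

## 5 The main theorem

**Lemma 5.1** *$W$ is a graded vertex algebra, with $\partial A=i[P,A]$ and with the antilinear involution $\theta A=A^*$. Its products are given by the expansion $A(x)B(x')=(Y(A,x-x')B)(x')$. The map $\iota(a)=a^{[d]}$, $a\in V_d$, is an embedding of $V$ in $W$ which commutes with $\theta$.*

**Proof:** The commutator of two fields is a distribution of finite order supported on the diagonal. So for large $N$ the distribution
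$$\Phi(x_1,\dots,x_k)=\prod_{j<l}(x_j-x_l)^N\,A_1(x_1)\cdots A_k(x_k)$$
does not depend on the order of the fields. By moving $A_j$ to either end, we see that the spectrum of $E_\lambda\Phi E_\lambda$ in $x_j$ lies in $[-\lambda,\lambda]$. Hence $\Phi$ is a smooth function whose derivatives are $P$-bounded forms.

These forms commute with the translation-smoothed elements of $\mathcal N(I)'$ when the $x_j$ lie well inside $I$. So the Taylor coefficients of $\Phi$ at the origin are fields. For $k=2$, define $x^NY(A_1,x)A_2$ to be the Taylor series of $\Phi(x,0)$. Since $P\ge0$, the product $A_1(x_1)A_2(x_2)$ is the boundary value of $(x_1-x_2)^{-N}\Phi$ from $\operatorname{Im}x_1<\operatorname{Im}x_2$.

For $k=3$, expand first in $x_2-x_3$ and then in $x_1-x_3$. We find that the Taylor series of $\Phi(x_1,x_2,0)$ is
$$(x_1-x_2)^Nx_1^Nx_2^N\,Y(A_1,x_1)Y(A_2,x_2)A_3.$$
This proves locality. The vacuum, translation and grading axioms are immediate.

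Finally insert (4.2) in the operator product expansion of $a(x)b(x')$, and apply both sides to $\Omega$. In each coefficient, compare the components of highest degree. This gives $\iota(a_{(n)}b)=\iota(a)_{(n)}\iota(b)$. Since $V$ is simple, $\iota$ is injective. $\square$

The vacuum expectation $\varphi$ is the projection of $W$ onto $W_0$. We give $W$ the inner product
$$\langle A(i)\Omega,B(i)\Omega\rangle=\varphi\big(Y(\theta A,-2i)B\big).$$
The space $W(i)\Omega$ is dense in $\mathcal H$. By Taylor expansion, its closure in $\mathcal H^\infty$ is translation invariant. So it is dense in $\mathcal H^\infty$.

Put $t=\iota(\omega)$ and $j=\omega^{[1]}$. Then
$$\omega(x)=t(x)+j(x)/\epsilon(x)+\chi(\omega)/\epsilon(x)^2. \tag{5.1}$$

**Lemma 5.2** *We have $t_{(0)}=\partial$ on $W$. In Case I we also have $j_{(0)}=0$.*

**Proof:** Let $g\in C_c^\infty(0,\infty)$ be equal to $\epsilon$ on an interval $I$. Consider the derivation $\delta=i[T(g)-H,\,\cdot\,]$ on products of fields smeared in $I$. It kills each $a(x)$ by (2.2).

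Also, every $\delta(X)$ has vacuum expectation zero. This is clear for the term $H$. For the term $T(g)$, the expectation is a multiple of the residue at infinity of $\epsilon(z)\langle t(z)X\rangle+\langle j(z)X\rangle$, and this function is $O(z^{-2})$.

Hence, for $B\in W_n$ and $x\in I$, the vector $\delta(B(x))\Omega$ is orthogonal to all $a(f)\Omega$ with $f$ supported in $I$. So it is zero. Explicitly,
$$\delta(B(x))=\begin{cases}(t_{(0)}B-\partial B)(x)+(j_{(0)}B)(x)&\text{in Case I},\\ x\,(t_{(0)}B-\partial B)(x)+(t_{(1)}B+j_{(0)}B-nB)(x)&\text{in Case II}.\end{cases}$$
The two terms have different degrees, so each of them vanishes. $\square$

We do not yet know that the $W_n$ are finite-dimensional.

**Lemma 5.3** *The space $W_1$ is complete.*

**Proof:** Let $A\in W_1$ be Hermitian. Skew-symmetry gives $A_{(0)}A=0$, so the commutators $[A(f),A(g)]$ are scalars. Use a dyadic partition of unity in frequency. Let $A_l$ be the piece of $A$ which lowers the energy by an amount between $2^{l-1}$ and $2^{l+1}$. Then $[A_l,A_l^*]=C4^l\|A\|^2$, so
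$$\|A_lE_\lambda\|^2\le\|A_l^*E_{\lambda-2^{l-1}}\|^2\le\|A_lE_{\lambda-2^{l-1}}\|^2+C4^l\|A\|^2 .$$
It follows that $\|A_lE_1\|^2\le C2^{l+1}\|A\|^2$. Also $A_lE_1=0$ for $l>1$.

The low-frequency remainder is $A(f_L)$, where $f_L(x)=L^{-1}f(x/L)$ and $L\to\infty$. These forms are uniformly $P$-bounded. They tend to zero on $W(i)\Omega$, since the matrix coefficients of $A(x)$ there are rational functions which vanish at infinity.

Summing over $l$ gives $\|E_1AE_1\|\le C\|A\|$, and so $\|E_\lambda AE_\lambda\|\le C\lambda\|A\|$. Therefore every Cauchy sequence in $W_1$ converges to a field. $\square$

The functional $A\mapsto t_{(2)}A$ on $W_1$ is bounded, by the Cauchy–Schwarz inequality. So there is a unique Hermitian $y\in W_1$ such that
$$\nu=t-\partial y$$
satisfies $\nu_{(2)}W_1=0$. On $W_1$ we write $(A,B)=-A_{(1)}B$. This form is positive definite on Hermitian vectors.

**Proposition 5.4** *$W$ is a simple unitary vertex operator algebra with conformal vector $\nu$. Its central charge is $c_W=c-12(y,y)$.*

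**Proof:** By Lemma 5.2, $\nu_{(0)}=\partial$. Skew-symmetry and the injectivity of $\partial$ in positive degrees then give $\nu_{(2)}\nu=0$ and $\nu_{(1)}\nu=2\nu$. So $\nu$ is a Virasoro vector, and comparison with $t_{(3)}t=c/2$ gives its central charge.

Let $\delta$ be $\nu_{(1)}$ minus the grading operator. It is a derivation which commutes with $\theta$ and with $\nu_{(2)}$, and $\varphi\circ\delta=0$. So it is skew-symmetric for the inner product. We show by induction on $n$ that $\delta W_n=0$.

Let $A,B\in\delta W_n$. By the inductive hypothesis, both are killed by $\nu_{(2)}$. Since $\varphi\circ\nu_{(2)}=0$, we have
$$0=\varphi\big(\nu_{(2)}Y(A,z)B\big)=(z^2\partial_z+2nz)\,\varphi\big(Y(A,z)B\big)+2z\,\varphi\big(Y(\delta A,z)B\big).$$
The first term on the right vanishes by homogeneity. Taking $B=\theta\delta A$ gives $\delta A=0$. So $\delta^2W_n=0$, and hence $\delta W_n=0$.

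Thus $\nu$ is a conformal vector, $W_0=\mathbb C1$ and $L_1W_1=0$. So $W$ has an invariant bilinear form [Ro]. The associated Hermitian form is $4^n$ times our inner product on quasi-primary vectors of weight $n$. Hence it is positive definite. It remains to prove that $\dim W_n<\infty$.

The correlators of $W$ are Möbius covariant. So the Cayley transform identifies $\mathcal H$ with the completion of $W$ for the invariant Hermitian form. Under this identification $P$ is a linear combination of $L_0$ and $L_{\pm1}$. For quasi-primary $A$, the operator $A(f)$ is the usual smeared vertex operator. Using rotations and a partition of unity, we see that all vertex operators of $W$ satisfy polynomial energy bounds.

The construction of [CKLW, §6], which uses these bounds but not finite-dimensionality, now gives a Möbius covariant family of von Neumann algebras $\mathcal W(I)$ on the circle. For bounded $I\subset\mathbb R$ we have $\mathcal W(I)\subset\mathcal N(I)$. So by Möbius covariance $\mathcal W$ is local, and it is a diffeomorphism covariant conformal net (loc. cit.).

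Henriques and Tener have shown that the $L_0$-eigenspaces in the vacuum sector of every conformal net are finite-dimensional; this is a consequence of [HT, Theorem B]. So $\dim W_n<\infty$. $\square$

Call a weight one vector $h$ *central* if $h_{(0)}=0$.

**Proposition 5.5** *There are a simple unitary vertex operator algebra $W$ and a graded embedding $\iota:V\to W$, commuting with $\theta$, such that $\iota(\omega)=\nu+\partial y$ with $y\in W_1$ Hermitian and central. Moreover:*

1. *in Case I, $W$ has a non-zero central vector of weight one;*
2. *in Case II, $c_W\le c-24\chi(\omega)$.*

**Proof:** Start with the algebra $W$ above. By (3.1), the connected two-point function of $\omega$ is
$$\frac{c/2}{(x-x')^4}+\frac{2\chi(\omega)}{\epsilon(x)\,\epsilon(x')\,(x-x')^2}.$$
Compute it again from (5.1), using $t=\nu+\partial y$ and $\nu_{(2)}j=0$. In Case I we get $2\chi(\omega)=-(j,j)$. So $j\ne0$, and $j$ is central by Lemma 5.2. In Case II we get
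$$2\chi(\omega)=2(y,j)-(j,j)\le(y,y),$$
and so $c_W=c-12(y,y)\le c-24\chi(\omega)$.

Both $\nu_{(1)}$ and $t_{(1)}=\nu_{(1)}-y_{(0)}$ act on $\iota(V)$ as the grading operator. So $y_{(0)}$ kills $\iota(V)$. Replace $W$ by its unitary subalgebra $\ker y_{(0)}$. This contains $\iota(V)$, $\nu$ and $y$, and in Case I it contains $j$. $\square$

We can now prove the main result.

**Theorem 5.6** *Every simple unitary vertex operator algebra $V\neq\mathbb C\mathbf 1$ has a realization $(*)$ such that*
$$\log\dim V_n\sim2\pi\sqrt{(r+c_R)\,n/6}.$$
*In particular $c_{\rm eff}$ exists and is the rational number $r+c_R$. If $V$ is not rational, the realization may be chosen with $r\ge1$.*

**Proof:** Let $R$ be a $C_2$-cofinite simple unitary vertex operator algebra. By [DRXZ, Theorem 1 and Proposition 3], $R$ is strongly rational, and its other irreducible modules have positive conformal weight. So $c_R$ is rational [DLM2]. Modular invariance [Z], with $S_{00}\ne0$ [H], gives
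$$\lim_{\beta\to0}\beta\log\operatorname{Tr}_Re^{-\beta L_0}=\pi^2c_R/6. \tag{5.2}$$
If $c<1$, then $V$ is a finite extension of a Virasoro minimal model, so it is $C_2$-cofinite.

We first show, by induction on $\lfloor c\rfloor$, that $V$ has some realization. If $V$ is $C_2$-cofinite, take $R=V$. Otherwise $c\ge1$, and we apply Proposition 5.5 to the character of Proposition 3.2.

Let $\mathfrak h\ne0$ be the space of central vectors in $W_1$. It generates a Heisenberg algebra whose zero modes vanish on $W$. So $W=M_{\mathfrak h}(1)\otimes W'$, where the commutant $W'$ is simple and unitary, of central charge at most $c-1$. Since $y\in\mathfrak h$, a realization of $W'$ gives a realization of $V$, and this one has $r\ge1$.

By (5.2), every realization satisfies
$$\limsup_{\beta\to0}\beta\log Z(\beta)\le\pi^2(r+c_R)/6. \tag{5.3}$$

Suppose that $V$ is not $C_2$-cofinite. By (5.3), the hypothesis of Proposition 3.3 holds. Apply Proposition 5.5 to the character given there. We obtain an embedding of $V$ in an algebra $W$ with $c_W\le c_-$. Split off the central Heisenberg factor of $W$ as before, and take a realization of the other factor. The result is a realization of $V$ with $r+c_R\le c_W\le c_-$.

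On the other hand, integrating the definition of $c_-$ gives
$$\liminf_{\beta\to0}\beta\log Z(\beta)\ge\pi^2c_-/6.$$
Together with (5.3), this proves that
$$\lim_{\beta\to0}\beta\log Z(\beta)=\pi^2(r+c_R)/6.$$
For $C_2$-cofinite $V$ the same formula is (5.2).

The numbers $\dim V_n$ are non-decreasing for $n\ge1$, because $\partial$ is injective there. So the asymptotic formula follows from the Tauberian theorem of Hardy and Ramanujan [HR].

Finally, suppose that $V$ is not rational and that this realization has $r=0$. Then $c_{\rm eff}=c$. The realization constructed first has $r\ge1$, and it satisfies $c_{\rm eff}\le r+c_R\le c$. So we may use it instead. $\square$

## 6 Algebras of small growth

The Heisenberg algebra of rank $r$ is a unitary conformal subalgebra of a lattice algebra $V_L$ of rank $r$. So Theorem 5.6 has the following consequence.

**Corollary 6.1** *Every simple unitary vertex operator algebra $V$ is a graded vertex subalgebra of a strongly rational unitary vertex operator algebra of central charge $c_{\rm eff}$. We have $c_{\rm eff}\le c$, and in the case of equality $V$ is a unitary conformal subalgebra. In particular, Cardy's formula $c_{\rm eff}=c$ fails whenever $c$ is irrational.*

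**Theorem 6.2** *Let $V$ be a simple unitary vertex operator algebra which is not rational.*

1. *If $c_{\rm eff}<2$, then $c_{\rm eff}=2-\frac6{m(m+1)}$ for some integer $m\ge2$.*
2. *If $c_{\rm eff}<3/2$, then $V$ is isomorphic to $M(1)$, to $M(1)^+$, or to $L(c,0)$ with $c\ge1$.*

**Proof:** Take the realization of Theorem 5.6 with $r\ge1$. If $c_{\rm eff}<2$, then $r=1$ and $c_R<1$. So (1) follows from the classification of unitary Virasoro modules [FQS].

If $c_{\rm eff}<3/2$, then $c_R=0$. So $V\subset M(1)$, with conformal vector $t=\nu+\partial y$.

Suppose that $y\ne0$, so that $c>1$. As a module for the modes of $t$, the quotient $M(1)/L(c,0)$ has character $q/\prod_k(1-q^k)$. This is the character of the irreducible Verma module of lowest weight $1$. So the quotient is irreducible, and $V$ is either $L(c,0)$ or all of $M(1)$. The second case is impossible, since $t_{(2)}y\ne0$ whereas $L_1V_1=0$.

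Suppose that $y=0$. Then $V$ is a unitary subalgebra lying between $L(1,0)=V_{A_1}^{SO(3)}$ and $M(1)=V_{A_1}^{SO(2)}$. By the Galois correspondence for compact groups [DM], [CGG], it is the fixed-point algebra of $SO(3)$, $O(2)$ or $SO(2)$. $\square$

**Corollary 6.3** *A simple unitary vertex operator algebra with $1<c<3/2$ is either strongly rational or isomorphic to $L(c,0)$.*
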